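\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Products of $L$-functions in typical short intervals]{Unconditional lower bounds for products of $L$-functions in typical short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $2(k_1,\dots,k_r)$th moment of a product of automorphic $L$-functions from below on almost all intervals of a fixed, sufficiently large length on the critical line. The bounds have the expected order below, at and above the freezing transition. We also prove the lower bound in the Fyodorov--Hiary--Keating conjecture for these products, to tight order and with the predicted right tail. The degrees and the real exponents $k_j>0$ are arbitrary. We use neither the Generalized Riemann Hypothesis, nor the Generalized Ramanujan Conjecture, nor any zero density estimate. The same results hold for the Dedekind zeta function of every number field.
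\end{abstract}

\maketitle

\section{Introduction}

An $L$-function is expected to behave on the critical line like a short Euler product, and distinct $L$-functions are expected to behave independently. Moments are the classical test of this picture. Let $\pi_1,\dots,\pi_r$ be distinct cuspidal automorphic representations of $\mathrm{GL}(d_1),\dots,\mathrm{GL}(d_r)$ over $\mathbb Q$, normalized to have central characters of finite order. For real $k_1,\dots,k_r>0$ put
$$F(t)=\prod_{j=1}^r|L(\tfrac12+it,\pi_j)|^{k_j},\qquad \kappa=\sqrt{k_1^2+\dots+k_r^2}.$$
Building on work of Heath-Brown \cite{HB}, Soundararajan \cite{Sound} and Harper \cite{Harper1}, Hagen \cite{Hagen1} showed that
\begin{equation}\label{global}
\int_1^T F(t)^2\dd t\asymp T(\log T)^{\kappa^2}
\end{equation}
under the Generalized Riemann Hypothesis (GRH) and the Generalized Ramanujan Conjecture (GRC). He asked how much of this survives unconditionally, and returned to the question in \cite{Hagen2}. Gun, Kumar and Thakur \cite{GKT} proved the lower bound without GRH for all positive moments of a single $L$-function from a wide class.

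A lower bound for a global moment says nothing about a typical piece of the critical line, since all the mass could lie on a few intervals. When $\kappa\ge1$ this is expected to happen. Fyodorov and Keating \cite{FK} predicted that the moments of $\zeta$ over a typical bounded interval \emph{freeze} beyond the second moment, and Arguin, Ouimet and Radziwi\l\l\ \cite{AOR} confirmed this up to a factor $(\log T)^{o(1)}$. The analogy with branching random walks suggests that the precise typical order, for a general product, is
$$\mathcal Z_\kappa(T)=\begin{cases}(\log T)^{\kappa^2},&\kappa<1,\\ (\log T)(\log\log T)^{-1/2},&\kappa=1,\\ (\log T)^{2\kappa-1}(\log\log T)^{-3\kappa/2},&\kappa>1.\end{cases}$$

The known lower bounds of this kind for $\zeta$ \cite{Naj,ABBRS,AOR,ABR2} pass from primes to the zeta function by means of the Riemann Hypothesis, a mollified second moment, or a zero density estimate near the critical line. These tools are unavailable for cuspidal $L$-functions of degree three or more. Our first theorem shows that they are not needed.

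\begin{thm}\label{thmMoments}
There is a constant $H$, depending only on the $\pi_j$ and the $k_j$, with the following property. For every $\varepsilon>0$ there is $c>0$ such that, if $T$ is large enough, then
$$\int_{-H}^{H}\prod_{j=1}^r|L(\tfrac12+it+ih,\pi_j)|^{2k_j}\dd h\ \ge\ c\,\mathcal Z_\kappa(T)$$
for all $t\in[T,2T]$ outside a set of measure at most $\varepsilon T$.
\end{thm}

For $\kappa<1$ this is best possible under GRH and GRC, by \eqref{global} and Markov's inequality. For $\kappa=1$ it matches Harper's upper bound for $\zeta$ \cite{Harper2}.

\subsection{Local maxima of $L$-functions}
Fyodorov, Hiary and Keating \cite{FHK,FK} conjectured that the maximum of $|\zeta|$ on a typical bounded interval of the critical line has order $\log T/(\log\log T)^{3/4}$. They also predicted that it exceeds this by a factor $e^y$ with probability of order $ye^{-2y}$. After the work in \cite{Naj,ABBRS,Harper2}, both statements were proved by Arguin, Bourgade and Radziwi\l\l\ \cite{ABR1,ABR2}. We prove their lower halves for all products of automorphic $L$-functions.

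\begin{thm}\label{thmMax}
Let $H$ be as in Theorem \ref{thmMoments}.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$ there is $c>0$ such that, if $T$ is large enough, then
$$\max_{|h|\le H}F(t+h)\ge c\left(\frac{\log T}{(\log\log T)^{3/4}}\right)^{\kappa}$$
for all $t\in[T,2T]$ outside a set of measure at most $\varepsilon T$.
\item[(ii)] For large $T$, uniformly in $0\le y\le\log\log T$,
$$\frac1T\meas\left\{t\in[T,2T]:\max_{|h|\le H}F(t+h)\ge\left(\frac{e^y\log T}{(\log\log T)^{3/4}}\right)^{\kappa}\right\}\gg(1+y)e^{-2y-y^2/\log\log T}.$$
\end{enumerate}
\end{thm}

The exponents enter only through their Euclidean norm $\kappa$, as they would for independent Gaussian fields. As far as we know, even the leading order $(\log T)^{1-o(1)}$ in (i) had not been proved for any cuspidal $L$-function of degree at least three.

\subsection{A corollary on Dedekind zeta functions}
The proofs use only three standard properties of $L$-functions, listed in Section \ref{secBackground}. No factorization into automorphic $L$-functions is needed.

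\begin{cor}\label{corDedekind}
Let $\mathbb K$ be any number field. Let $G$ be the Galois group of its normal closure, $G'$ the subgroup fixing $\mathbb K$, and $\varrho$ the number of double cosets in $G'\backslash G/G'$. For every $k>0$, Theorems \ref{thmMoments} and \ref{thmMax} hold with $F(t)=|\zeta_{\mathbb K}(\frac12+it)|^k$ and $\kappa=k\sqrt\varrho$.
\end{cor}

If $\mathbb K$ is Galois over $\mathbb Q$, then $\varrho=[\mathbb K:\mathbb Q]$.

\subsection{Proof strategy}
On GRH, the inequality of Soundararajan \cite{Sound} and Chandee \cite{Chandee} bounds $F(t)$ from above in terms of a short Euler product. Our main new tool, Proposition \ref{propConverse}, is an unconditional inequality in the opposite direction. Suppose that the short Euler product does not oscillate unusually fast near $t$. Then its square at $t$ is at most a constant times a Poisson average of $F^2$, at scale $1/\log T$, around $t$.

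The starting point is that of Heath-Brown \cite{HB}, also used in \cite{GKT}: an $L$-function is very close to its truncation far to the right, and convexity carries this information towards the critical line. We need this at a single point, with only a constant loss. There is also a difficulty when the ratios of the $k_j$ are irrational. If there are zeros off the line, no power of $\prod_jL(s,\pi_j)^{k_j}$ need be holomorphic. We approximate $(k_1,\dots,k_r)$ by several rational directions, which requires upper bounds for the individual $L$-functions. We obtain these from the functional equation by a bootstrapping argument.

It remains to find enough points where the short Euler product is both large and regular. For this we use Bramson's second moment method with a barrier \cite{Bramson}. As in \cite{Harper1,Harper2,ABR2}, we cut the primes into scales and treat each scale with its own precision. As in \cite{ABR2}, we compare with a Gaussian random walk box by box. We give a full proof, since we must do without GRC and must also control the oscillation at the points we find.

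We do not obtain upper bounds, and the method does not reach an arbitrary fixed value of $H$. It also does not show that the individual $L$-functions are large simultaneously. These problems remain open in high degree.

Section \ref{secBackground} collects the facts we need about $L$-functions. Section \ref{secConverse} proves the pointwise inequality, and Section \ref{secEuler} studies the short Euler product. The results above are deduced in Section \ref{secDeduce}.

\section{Background on $L$-functions and short Euler products}\label{secBackground}

\subsection{Three properties}
We consider functions $L_1,\dots,L_r$ such that the following hold for some $B\ge1$ and $0<\delta\le\frac12$.
\begin{enumerate}
\item[(L1)] For $\Re s>\frac32$ we have $L_j(s)=\exp\sum_p\sum_{\nu\ge1}b_j(p^\nu)p^{-\nu s}$, where $|b_j(p^\nu)|\le Bp^{\nu(1/2-\delta)}$. For each fixed $\nu\ge2$,
$$\sum_p|b_j(p^\nu)|^2(\log p)^2p^{-\nu}<\infty.$$
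\item[(L2)] Each $L_j$ is meromorphic with finitely many poles. For $0\le x\le4$ and large $t$,
$$|L_j(\tfrac12+x+it)|\le t^B,\qquad |L_j(\tfrac12-x+it)|\le t^{Bx}|L_j(\tfrac12+x+it)|.$$
\item[(L3)] There are constants $c_{jl}$ with $\sum_{p\le x}b_j(p)\overline{b_l(p)}\log p=c_{jl}x+O(x/\log x)$.
\end{enumerate}
Given $k_1,\dots,k_r>0$, put
$$F(t)=\prod_j|L_j(\tfrac12+it)|^{k_j},\qquad b=\sum_jk_jb_j,\qquad\kappa^2=\sum_{j,l}c_{jl}k_jk_l.$$
We shall prove Theorems \ref{thmMoments} and \ref{thmMax} for any such functions with $\kappa>0$. Implied constants may depend on the $L_j$ and the $k_j$. Dependence on the parameters $A$ and $K$ introduced below is shown by subscripts, and $T$ is always large in terms of them.

\begin{lem}\label{lemAutomorphic}
The functions $L_j(s)=L(s,\pi_j)$ satisfy \textup{(L1)--(L3)}, with $c_{jj}=1$ and $c_{jl}=0$ for $j\ne l$.
\end{lem}

\begin{proof}
Here $b_j(p^\nu)=a_j(p^\nu)/\nu$, where $a_j(p^\nu)$ is the sum of the $\nu$th powers of the local parameters of $\pi_j$ at $p$. These parameters have modulus at most $p^{1/2-1/(d_j^2+1)}$ \cite{RS}. The convergence in (L1) is Hypothesis H of Rudnick and Sarnak, proved in every degree by Jiang \cite[Theorem 1.1]{Jiang}.

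The first part of (L2) is the convexity bound. The second follows from the functional equation, because the gamma factor has logarithmic derivative $O(\log t)$ in fixed vertical strips \cite[Chapter 5]{IK}.

Let $\Lambda_{jl}(m)$ be the coefficients of $-(L'/L)(s,\pi_j\times\widetilde\pi_l)$. By Harcos and Thorner \cite[Theorem 2.1]{HT}, with the stated values of $c_{jl}$,
$$\sum_{m\le x}\Lambda_{jl}(m)=c_{jl}x+O(x/\log x).$$
Powers of ramified primes contribute $O(x^{1-\delta})$, by the local bounds in \cite[Section 3]{HT}. For the other primes, $\Lambda_{jl}(p^\nu)=a_j(p^\nu)\overline{a_l(p^\nu)}\log p$. By (L1) and Cauchy--Schwarz, the series $\sum_p\sum_{\nu\ge2}|\Lambda_{jl}(p^\nu)|p^{-\nu}\log p^\nu$ converges. So the higher prime powers contribute $O(x/\log x)$, and (L3) follows.
\end{proof}

\subsection{The short Euler product}
Fix an integer $\nu_0\ge2/\delta$, so that
\begin{equation}\label{highpowers}
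\sum_p\sum_{\nu>\nu_0}|b_j(p^\nu)|p^{-\nu/2}<\infty.
\end{equation}
Let $n$ be the largest integer with $e^n\le(\log T)/(100\nu_0)$, and put $\ell=e^n$ and $X=e^\ell$. Thus $\ell\asymp\log T$. Define
$$P_j(s)=\sum_{p\le X}\sum_{\nu\ge1}\frac{b_j(p^\nu)}{p^{\nu s}},\qquad P=\sum_jk_jP_j.$$
We measure the oscillation near $t$ by
$$R(t)=\sum_{j=1}^r\int_{-\infty}^\infty\big|\Re P_j(\tfrac12+it+iy/\ell)-\Re P_j(\tfrac12+it)\big|^8\frac{\dd y}{1+y^2}.$$

Let $\mathcal P_m$ be the set of primes with $e^{m-1}<\log p\le e^m$, and put
$$Y_m(t)=\frac{\sqrt2}{\kappa}\Re\sum_{p\in\mathcal P_m}\sum_{\nu\le\nu_0}\frac{b(p^\nu)}{p^{\nu(1/2+it)}}.$$
More generally, a \emph{variable of scale $m$} is a function
$$W(t)=\Re\sum_{p\in\mathcal P_m}\sum_{\nu\le\nu_0}c(p^\nu)p^{-i\nu t},\qquad |c(p^\nu)|\le C_1p^{-\nu/2}\sum_j|b_j(p^\nu)|.$$
Here $C_1\ge2\nu_0$ is fixed and large enough that every shift $Y_m(t+h)$ qualifies.

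We write $\PP$ and $\E$ for probability and expectation when $t$ is uniform on $[T,2T]$. We write $\EE$ for expectation in the random model, where the $p^{-it}$ are replaced by independent variables, uniform on the unit circle. We also use $\EE$ for Gaussian expectations.

In the model, a variable $W$ of scale $m$ is a sum over $p$ of independent centred terms, each of size $O(\exp(-\delta e^{m-1}))$. By (L1) and (L3), the squares of their maxima have bounded sum. So Hoeffding's inequality gives a constant $C_2\ge 1$ with
\begin{equation}\label{subgaussian}
\EE W^{2q}\le(C_2q)^q\qquad(q=1,2,\dots).
\end{equation}

\begin{lem}\label{lemCov}
For distinct $h,h'\in[0,1]$,
$$\EE Y_m(t+h)^2=1+O(e^{-m}),\qquad \EE Y_m(t+h)Y_m(t+h')\ll\frac{e^{-m}}{|h-h'|}.$$
\end{lem}

\begin{proof}
For a difference $u=h-h'$, possibly zero, the covariance equals
$$\frac1{\kappa^{2}}\sum_{p\in\mathcal P_m}\sum_{\nu\le\nu_0}\frac{|b(p^\nu)|^2}{p^\nu}\cos(\nu u\log p)=\int_{e^{m-1}}^{e^m}\frac{\cos uv}{v}\dd v+O(e^{-m}).$$
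Here we used (L3) and partial summation for $\nu=1$, and (L1) for $\nu\ge2$. If $u\neq0$, integrate by parts.
\end{proof}

\section{Lower bound at a regular point}\label{secConverse}

\begin{prop}\label{propConverse}
There is a constant $H_0$, depending only on the $L_j$ and the $k_j$, such that the following holds for every $A\ge1$ and all $T$ large in terms of $A$. If $t\in[T,3T]$ and $R(t)\le A$, then
$$\int_{-H_0\ell}^{H_0\ell}F(t+y/\ell)^2\frac{\dd y}{1+y^2}\gg_A\exp\big(2\Re P(\tfrac12+it)\big).$$
\end{prop}

\begin{proof}
\textbf{Step 1: setting up.} We may assume that the $k_j$ are linearly independent over $\mathbb Q$. Indeed, take the smallest rational subspace of $\mathbb R^r$ containing $k=(k_1,\dots,k_r)$. It has a basis of vectors with positive integer entries in which $k$ has positive coordinates. By minimality, these coordinates are linearly independent over $\mathbb Q$. Replace the $L_j$ by the products of their powers given by the basis vectors, and the $k_j$ by the coordinates. This leaves $F$ and $P$ unchanged, and multiplies $A$ and $B$ by constants. We keep the same $X$.

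Write $s=\frac12+it+w/\ell$ and $w=x+iy$. Put
$$u_j(w)=\log|L_j(s)|-\Re P_j(\tfrac12+it),\qquad v_j(w)=\Re P_j(s)-\Re P_j(\tfrac12+it),$$
and $u=\sum_jk_ju_j$. The $u_j$ are subharmonic near the rectangle
$$\mathcal R=\{|x|\le4\ell,\ |y|\le H_0\ell\},$$
and the $v_j$ are bounded and harmonic in $x\ge0$. We must show that
$$I:=\int_{-H_0\ell}^{H_0\ell}e^{2u(iy)}\frac{\dd y}{1+y^2}\gg_A1,$$
so we may assume that $I\le1$.

For $x\ge1$, the Poisson kernel of the right half-plane satisfies
\begin{equation}\label{poisson}
\frac1\pi\frac{x}{x^2+(y'-y)^2}\le\frac{2|w|^2}{1+y'^2}.
\end{equation}
Let $\widetilde v_j$ be the Poisson integral of the boundary values of $|v_j|$. It is a harmonic majorant of $|v_j|$. By \eqref{poisson}, H\"older's inequality and $R(t)\le A$,
\begin{equation}\label{vbound}
|v_j(w)|\le\widetilde v_j(w)\ll_A|w|^{1/4}\qquad(x\ge1).
\end{equation}
Taking $w=4\ell$ shows that $|\Re P_j(\frac12+it)|\le\ell$. Hence (L2) gives a constant $C_0\ge1$, independent of $A$ and $H_0$, such that in $\mathcal R$
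\begin{equation}\label{apriori}
u_j(w)\le C_0\ell,\qquad\text{and}\qquad u_j(-x+iy)\le u_j(x+iy)+C_0x\quad\text{for }x\ge0.
\end{equation}
Set
$$\Lambda=16C_0,\qquad\theta=\frac1{5\Lambda},\qquad\eta=\frac{\theta}{32r}.$$

There are arbitrarily large real $q$ for which some integer vector $a$ satisfies
\begin{equation}\label{dirichlet}
0\le a_j-qk_j\le\eta\qquad(1\le j\le r).
\end{equation}
To see this, apply Dirichlet's theorem and then decrease $q$ slightly to make the differences non-negative. These vectors $a$ span $\mathbb R^r$. Otherwise they would all be orthogonal to a non-zero integer vector $z$, and $q\,z\cdot k$ would be bounded although $z\cdot k\ne0$. Fix $r$ linearly independent vectors $a$ of this kind. Then choose $H_0\ge12$ so that, for each of them,
\begin{equation}\label{chooseH}
16C_0q(k_1+\dots+k_r)H_0^{-2}\le\tfrac18.
\end{equation}

\textbf{Step 2: harmonic measure.} Call $w$ \emph{central} if $1\le x\le\ell$ and $|y|\le H_0\ell/2$. For central $w$, let $\omega$ be the harmonic measure at $w$ of the rectangle $\{0<x'<4\ell,\ |y'|<H_0\ell\}$. Integrating the harmonic functions $x'$, $y'$, $(y'-y)^2+x'(4\ell-x')$ and $\Re\sqrt{x'+iy'}$ gives
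$$\int x'\dd\omega=x,\quad\int y'\dd\omega=y,\quad\int(y'-y)^2\dd\omega\le4\ell x,\quad\int|y'|^{1/2}\dd\omega\le\sqrt2\,|w|^{1/2}.$$
Since $H_0\ge12$, it follows that
\begin{equation}\label{sides}
\omega(\text{horizontal sides})\le\frac{16x}{H_0^2\ell},\qquad\frac x{8\ell}\le\omega(\text{right side})\le\frac x{4\ell}.
\end{equation}
It also follows that the function
$$Q(w)=\Lambda|x|+\frac{\Lambda y^2}{H_0^2\ell}+|y|^{1/2}$$
satisfies $\int Q\dd\omega\le2Q(w)$.

On the left side, $\omega$ is dominated by the Poisson measure. Write $u^+=\max(u,0)$. By \eqref{poisson}, Jensen's inequality and $I\le1$, the left side contributes at most $\frac12\log(1+2|w|^2)$ to $\int u^+\dd\omega$. Let $\Gamma$ be the union of the left and horizontal sides. Using \eqref{apriori}, \eqref{chooseH} and \eqref{sides} on the horizontal sides, we get
\begin{equation}\label{uplus}
q\int_\Gamma u^+\dd\omega\le\frac x8+O(|w|^{1/4}).
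\end{equation}

\textbf{Step 3: comparison with the Euler product.} Let $M$ be the least non-negative number such that $u_j\le M+Q$ on $\mathcal R$ for every $j$. Write $E(w)=M+Q(w)$. We claim that
\begin{equation}\label{claim}
|u_j(w)|\ll_AE(w)^{1/2}\qquad(1\le j\le r)
\end{equation}
whenever $w$ is central, $x\ge\theta E(w)$, and $E(w)$ is large enough in terms of $A$.

For each of our vectors $a$, consider the holomorphic function
$$G_a(w)=\prod_j\big(L_j(s)e^{-P_j(s)}\big)^{a_j}.$$
On the right side we have $\Re s=\frac92$, and (L1) gives $G_a-1\ll X^{-3}$. Thus $\log|G_a-1|\le-2\ell$ there. On $\Gamma$, by \eqref{dirichlet},
$$\log|G_a-1|\le\log2+qu^++\eta\sum_ju_j^++\sum_ja_j|v_j|.$$
We integrate against $\omega$, using the subharmonicity of $\log|G_a-1|$. We have $\int u_j^+\dd\omega\le2E(w)$, $\int|v_j|\dd\omega\le\widetilde v_j(w)$ and $|w|\ll E(w)^2$. So \eqref{vbound}, \eqref{sides} and \eqref{uplus} give
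$$\log|G_a(w)-1|\le-\frac x4+\frac x8+2r\eta E(w)+O_A\big(E(w)^{1/2}\big)\le-\frac{\theta}{16}E(w)+O_A\big(E(w)^{1/2}\big).$$
For large $E(w)$ this is at most $-1$. Then
$$\Big|\sum_ja_j\big(u_j(w)-v_j(w)\big)\Big|=\big|\log|G_a(w)|\big|\le1.$$
This holds for $r$ independent vectors $a$, so $u_j(w)=v_j(w)+O(1)$ for each $j$. Now \eqref{claim} follows from \eqref{vbound}.

\textbf{Step 4: $M$ is bounded.} Suppose that $M$ is large in terms of $A$. Choose $j$ and $w_0=x_0+iy_0\in\mathcal R$ with $u_j(w_0)=E(w_0)$, and call this value $E_0$. By \eqref{apriori}, $Q(w_0)<E_0\le C_0\ell$. Hence $|x_0|<E_0/\Lambda\le\ell/16$ and $|y_0|\le H_0\ell/4$. Consider the rectangle
$$\mathcal S=\{|x|\le E_0/\Lambda,\ |y-y_0|\le E_0/C_0\}.$$
It contains $w_0$ and lies in $|y|\le H_0\ell/2$. On $\mathcal S$,
$$M\le E(w)\le M+2Q(w_0)+E_0+\frac{2\Lambda E_0^2}{C_0^2H_0^2\ell}+E_0^{1/2}\le5E_0.$$

On the right side of $\mathcal S$ we have $x=5\theta E_0\ge\theta E(w)$, so \eqref{claim} gives $u_j\ll_AE_0^{1/2}$. By \eqref{apriori}, $u_j\le E_0/16+O_A(E_0^{1/2})$ on the left side. On the horizontal sides $u_j\le5E_0$. Their harmonic measure in $\mathcal S$ from $w_0$ is at most $(C_0/\Lambda)^2=1/256$, as one sees from the harmonic function $(y-y_0)^2+(E_0/\Lambda)^2-x^2$. By subharmonicity,
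$$E_0=u_j(w_0)\le\frac{E_0}{16}+\frac{5E_0}{256}+O_A(E_0^{1/2}).$$
Thus $M\le E_0\ll_A1$.

\textbf{Step 5: conclusion.} Take $w=x$ real, equal to a sufficiently large constant depending on $A$. By Step 4, $E(w)=M+\Lambda x\le2\Lambda x$. So \eqref{claim} applies, and $u(w)=O_A(1)$. Let $\widetilde u$ equal $u$ on the left side of the rectangle in Step 2, and $0$ on the other sides. Subharmonicity, \eqref{apriori} and \eqref{sides} give $u(w)\le\int\widetilde u\dd\omega+O(x)$. By Jensen's inequality and \eqref{poisson},
$$1\ll_A\exp\Big(2\int\widetilde u\dd\omega\Big)\le\int e^{2\widetilde u}\dd\omega\le2x^2I+O(x/\ell).$$
Hence $I\gg_A1$ for large $T$.
\end{proof}

\section{Large values of the short Euler product}\label{secEuler}

Let $K$ be a large integer, and put
$$\cI=\{m:K<m\le n-K\},\qquad N=n-2K,\qquad\Delta_m=\min(m,n-m),\qquad D_m=4\Delta_m^{10}.$$
We study the vector $\mathbf Y(t)=(Y_m(t))_{m\in\cI}$, together with
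$$R^*(t)=R(t)+\Big|\Re P(\tfrac12+it)-\frac{\kappa}{\sqrt2}\sum_{m\in\cI}Y_m(t)\Big|^8.$$
In any dimension, $\gamma$ denotes the standard Gaussian measure and $Z$ a vector with this law.

\subsection{Comparison with a Gaussian vector}

\begin{lem}\label{lemMean}
For $m\in\cI$, let $g_m$ be a polynomial in two variables of scale $m$, of degree at most $D_m$ and with coefficients of modulus at most $e^{D_m^2}$. Let $W$ be either $1$ or a variable whose scale lies in $(n-K,n]$. Then
$$\E\Big[W^8\prod_{m\in\cI}g_m\Big]=\EE W^8\prod_{m\in\cI}\EE g_m+O(T^{-1/2}).$$
\end{lem}

\begin{proof}
Expand the product as a linear combination of terms $(a/a')^{it}$. The model expectation is the constant term. As $K$ is large, $\sum_{m\in\cI}e^mD_m\le e^n$. So only integers with $aa'\le X^{9\nu_0}\le T^{1/10}$ occur. The coefficients in the expansion of $g_m$ have absolute sum at most $\exp(3e^mD_m)$. For the whole product this sum is therefore at most $X^{27}\le T^{1/10}$. Finally, $\E(a/a')^{it}\ll aa'/T$ when $a\ne a'$.
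\end{proof}

\begin{lem}\label{lemGauss}
Let $D$ be large. Let $g\ge0$ be a polynomial on $\mathbb R$ or $\mathbb R^2$, of degree at most $D$, with $\EE g(Z)\le1$. Then its coefficients have modulus at most $e^{O(D)}$. Let $Y$ be a finite sum of independent centred vectors, each of length at most $e^{-D^2}$. If the covariance matrix of $Y$ is within $O(D^{-3})$ of the identity, then
$$\EE g(Y)=(1+O(1/D))\,\EE g(Z)+O(e^{-D}).$$
\end{lem}

\begin{proof}
The integral of $g$ over $[-1,1]$ or $[-1,1]^2$ is $O(1)$. Expanding in Legendre polynomials gives the bound on the coefficients.

Let $Z'$ be a centred Gaussian vector with the covariance of $Y$. Cumulants add over independent summands, so each joint cumulant of $Y$ of order $q$, with $3\le q\le D$, is $O(q^qe^{-D^2})$. A moment of order at most $D$ is a sum of at most $D^D$ products of cumulants. So these moments of $Y$ and $Z'$ differ by at most $D^{O(D)}e^{-D^2}$, and $\EE g(Y)=\EE g(Z')+O(e^{-D})$. On $|z|\le D$ the densities of $Z'$ and $Z$ have ratio $1+O(1/D)$. The region $|z|>D$ contributes $O(e^{-D})$ to either expectation.
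\end{proof}

A \emph{cell} of scale $m$ is an interval $[c,c+\Delta_m^{-2})$ with $c\in\Delta_m^{-2}\mathbb Z$ that is contained in $[-\sqrt{\Delta_m},\sqrt{\Delta_m}]$. Every cell $J$ has $\gamma(J)\ge e^{-\Delta_m}$. A \emph{box} is a product $\mathbf J=\prod_{m\in\cI}J_m$ of cells.

\begin{lem}\label{lemSandwich}
For every cell $J$ of scale $m\in\cI$ there are polynomials $f^-\le\mathbf 1_J\le f^+$ on $\mathbb R$, of degree at most $2\Delta_m^{10}$, with $\EE(f^+-f^-)(Z)\ll\Delta_m^{-3}\gamma(J)$.
\end{lem}

\begin{proof}
Let $d=\Delta_m^{10}$, and let $\phi_l$ be the orthonormal polynomials for $\gamma$. We use the Chebyshev--Markov--Stieltjes construction \cite[\S I.5]{Freud}. For each real $x$, it gives a minorant of $\mathbf 1_{(-\infty,x)}$ and a majorant of $\mathbf 1_{(-\infty,x]}$. Both are polynomials of degree at most $2d$, and their Gaussian means differ by at most $(\sum_{l<d}\phi_l(x)^2)^{-1}$.

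Let $x$ be an endpoint of $J$. Mehler's formula states that
$$\sum_{l\ge0}\rho^l\phi_l(x)^2=(1-\rho^2)^{-1/2}\exp\Big(\frac{\rho x^2}{1+\rho}\Big)\qquad(0<\rho<1).$$
At $\rho=1-10/d$ the sum is at least $\frac1{10}\sqrt d\,e^{x^2/2}$. By comparison with $\rho=1-5/d$, the terms $l\ge d$ contribute at most $e^{-5}\sqrt d\,e^{x^2/2}$. So the two means differ by $O(\Delta_m^{-5}e^{-x^2/2})$, while $\gamma(J)\asymp\Delta_m^{-2}e^{-x^2/2}$. Now subtract the polynomials belonging to the two endpoints.
\end{proof}

\begin{prop}\label{propBoxes}
Let $\mathbf J$ be a box and let $h,h'\in[0,1]$. Let $\mathcal E$ be the event $\mathbf Y(t+h)\in\mathbf J$.
\begin{enumerate}
\item[(i)] We have $\PP(\mathcal E)=(1+O(1/K))\gamma(\mathbf J)$.
\item[(ii)] Let $\cI'\subset\cI$, and suppose that $|h-h'|e^m\ge\Delta_m^{30}$ for all $m\in\cI'$. Then for any cells $J_m'$,
$$\PP\big(\mathcal E,\ Y_m(t+h')\in J_m'\text{ for all }m\in\cI'\big)\le(1+O(1/K))\gamma(\mathbf J)\prod_{m\in\cI'}\gamma(J'_m).$$
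\item[(iii)] We have $\E[\mathbf 1_{\mathcal E}R^*(t+h)]\ll_K\gamma(\mathbf J)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f_m^\pm$ be the polynomials of Lemma \ref{lemSandwich} for $J_m$, evaluated at $Y_m(t+h)$. By telescoping,
$$\prod_mf_m^+-\sum_m(f_m^+-f_m^-)\prod_{m'\ne m}f_{m'}^+\ \le\ \mathbf 1_{\mathcal E}\ \le\ \prod_mf_m^+.$$
Since $m>K$ and $D_m\le4m^{10}$, each prime contributes far less than $e^{-D_m^2}$ to $Y_m$. So Lemmas \ref{lemCov} and \ref{lemGauss}, with $D=D_m$, give
$$\EE f_m^+=(1+O(\Delta_m^{-3}))\gamma(J_m),\qquad\EE(f_m^+-f_m^-)\ll\Delta_m^{-3}\gamma(J_m).$$
As $\sum_m\Delta_m^{-3}\ll1/K$, part (i) follows from Lemma \ref{lemMean}. Here and below, the error term of that lemma is negligible because $\gamma(\mathbf J)\ge e^{-n^2}$.

For (ii), multiply $f_m^+$ by the majorant for $J'_m$, evaluated at $Y_m(t+h')$, whenever $m\in\cI'$. By Lemma \ref{lemCov}, the covariance matrix of the pair is within $O(D_m^{-3})$ of the identity. So the same argument applies.

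For (iii), write $\|f\|=(\E[\mathbf 1_{\mathcal E}f^8]/\gamma(\mathbf J))^{1/8}$. This is a seminorm, and $\|1\|\ll1$. Let $W$ be a variable of scale $m$. If $m\in\cI$, put $\tau=(eC_2\Delta_m)^{1/2}$. Then
$$\mathbf 1_{\mathcal E}W^8\le\tau^8\big(f_m^++(W/\tau)^{2\Delta_m}\big)\prod_{m'\ne m}f^+_{m'},$$
and $\EE(W/\tau)^{2\Delta_m}\le e^{-\Delta_m}\le\gamma(J_m)$ by \eqref{subgaussian}. So Lemma \ref{lemMean} gives $\|W\|\ll\Delta_m^{1/2}$. If $n-K<m\le n$, it gives $\|W\|\ll1$ directly. In both cases
$$\|W\|\ll(1+n-m)^{1/2}.$$

Now consider the difference $\Re P_j(\frac12+it+ih+iy/\ell)-\Re P_j(\frac12+it+ih)$. By \eqref{highpowers}, the terms with $\nu>\nu_0$ or $\log p\le e^K$ contribute $O_K(1)$. The remaining terms with $p\in\mathcal P_m$ add up to $\min(1,|y|e^{m-n})$ times a variable of scale $m$. So the seminorm of the difference is
$$\ll_K1+\sum_{l\ge0}\min(1,|y|e^{-l})(1+l)^{1/2}\ll\log^{3/2}(2+|y|).$$
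The eighth power of this is integrable against $\dd y/(1+y^2)$, which deals with $R$. The expression inside the second term of $R^*$ is a constant multiple of $\sum_{n-K<m\le n}Y_m$, plus $O_K(1)$. Its seminorm is therefore $O_K(1)$.
\end{proof}

\subsection{A barrier estimate}
Put
$$\lambda=\sqrt2-\frac{3\log N}{2\sqrt2\,N},\qquad\langle j\rangle=\min(j,N-j),\qquad\kappa_0=\min(1,\kappa).$$
Call a pair $\alpha,\beta\ge0$ \emph{admissible} if $\alpha\beta=0$ and the number $V=\lambda N+\alpha-\beta$ lies in $[\kappa_0N,4N]$. Define
$$\mu(\alpha,\beta)=\frac{(1+\alpha)(1+\beta)}{N^{3/2}}e^{-V^2/(2N)}.$$
Note that $\mu(0,\beta)\ge\mu(0,0)\asymp e^{-N}$.

For $z=(z_m)_{m\in\cI}$ and $0\le j\le N$, let
$$U_j=\alpha+\lambda j-(z_{K+1}+\dots+z_{K+j}).$$
Let $c_0>0$ be a small absolute constant. Let $\cA_0$ be the set of $z$ such that, for all $m$ and $j$,
$$|z_m|\le\sqrt{\Delta_m}-1,\qquad U_j\ge c_0\langle j\rangle^{1/10}-1,\qquad\beta\le U_N\le\beta+1.$$
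Let $\cA\supset\cA_0$ be the union of the boxes that meet $\cA_0$. Since $\sum_m\Delta_m^{-2}\le1$, every $z\in\cA$ satisfies
\begin{equation}\label{inA}
U_j\ge c_0\langle j\rangle^{1/10}-2,\qquad|U_N-\beta|=\Big|\sum_mz_m-V\Big|\le2.
\end{equation}
Let $\cB_j$ be the projection of $\cA$ onto the last $N-j$ coordinates. Thus $\cB_0=\cA$, and we set $\gamma(\cB_N)=1$.

\begin{lem}\label{lemBallot}
There is $c_1>0$ such that, uniformly for admissible pairs and $0\le j\le N$,
$$\gamma(\cA)\gg\mu(\alpha,\beta),\qquad\gamma(\cB_j)\ll\exp\big(j-c_1\langle j\rangle^{1/10}\big)\,\mu(0,\beta).$$
\end{lem}

\begin{proof}
We use two standard facts \cite{RY}. A Brownian bridge of duration $\tau$ from $a>0$ to $a'>0$ stays positive with probability $1-e^{-2aa'/\tau}$. Conditioned on doing so, it is a three-dimensional Bessel bridge. That is, it is distributed as the norm of a Brownian bridge in $\mathbb R^3$ between random points of norms $a$ and $a'$.

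Under $\gamma$, the $U_j+1$ are the values at integer times of a Brownian motion with drift $\lambda$ started at $\alpha+1$. Its endpoint lies in $[\beta+1,\beta+2]$ with probability $\gg N^{-1/2}e^{-V^2/(2N)}$. Given the endpoint, it stays positive with probability $\gg(1+\alpha)(1+\beta)/N$. Condition on this as well, and pass to the bridge in $\mathbb R^3$.

At time $j$ this bridge is Gaussian, with variance at least $\langle j\rangle/2$ in each coordinate. So for $0<j<N$, its norm is below $c_0\langle j\rangle^{1/10}$ with probability $O(c_0^3\langle j\rangle^{-6/5})$. Its unit increments are Gaussian with bounded mean and with variance at most $1$ in each coordinate. So $|z_m|>\sqrt{\Delta_m}-1$ has probability $O(e^{-\Delta_m/4})$. For small $c_0$ and large $K$, all these probabilities add up to at most $\frac12$. This proves the first bound.

The second bound is clear for $j=N$. Let $N'=N-j\ge1$, and put
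$$\widetilde U_l=\beta+5+\sum_{l<l'\le N}(z_{K+l'}-\lambda)\qquad(j\le l\le N).$$
Read backwards, this is a Gaussian walk with drift $-\lambda$ started at $\beta+5$. On $\cB_j$ we have $\widetilde U_l\ge1+c_0\langle l\rangle^{1/10}$, by \eqref{inA}. Join these values by independent Brownian bridges. The resulting path is positive with conditional probability $\prod_l(1-e^{-2\widetilde U_l\widetilde U_{l+1}})\gg1$. Hence
$$\gamma(\cB_j)\ll\frac{1+\beta}{N'^{3/2}}\int_{c_0\langle j\rangle^{1/10}}^\infty v\,e^{-\xi^2/(2N')}\dd v,\qquad\xi=v-5-\beta+\lambda N'.$$
Put $\rho=\lambda-\beta/N\in[\kappa_0,\sqrt2]$, so that $\xi=v-5+\rho N-\lambda j$. Then
$$\frac{\xi^2}{2N'}\ge\rho\xi-\frac{\rho^2N'}2\ge\rho(v-5)+\frac{\rho^2N}2-\frac{\lambda^2j}2.$$
Since $e^{\lambda^2j/2}\ll e^jN^{-3j/(2N)}$, we obtain
$$\gamma(\cB_j)\ll e^j\mu(0,\beta)\Big(\frac{N^{N'/N}}{N'}\Big)^{3/2}\int_{c_0\langle j\rangle^{1/10}}^\infty ve^{-\kappa_0v}\dd v.$$
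Finally $N^{N'/N}\ll N'$, because $(\log x)/x$ decreases for $x\ge3$.
\end{proof}

\subsection{Counting regular high points}
For an admissible pair, let $\cN(t)$ be the measure of the set of $h\in[0,1]$ with $\mathbf Y(t+h)\in\cA$. Let $\cN^*(t)$ be the measure of the subset on which also $R^*(t+h)\le A$.

\begin{prop}\label{propCount}
Let $K$ be large, and let $A$ be large in terms of $K$. The following bounds hold uniformly over admissible pairs.
\begin{enumerate}
\item[(i)] If $\alpha=0$, then $\PP\big(\cN^*<\frac12\gamma(\cA)\big)\ll1/K$.
\item[(ii)] If $\beta=0$, then $\PP(\cN^*>0)\gg(1+\alpha)e^{-\sqrt2\alpha-\alpha^2/(2N)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $g=\gamma(\cA)$. Sum parts (i) and (iii) of Proposition \ref{propBoxes} over the boxes in $\cA$, and apply Markov's inequality to $R^*$. For $A$ large in terms of $K$, this gives
\begin{equation}\label{firstmoment}
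\E\cN=(1+O(1/K))g,\qquad\E(\cN-\cN^*)\le g/K.
\end{equation}

We have $\Delta_{K+j}=K+\langle j\rangle$, and the numbers $\epsilon_j=e^{-K-j}(K+\langle j\rangle)^{30}$ decrease with $j$. If $|h-h'|\ge\epsilon_j$, then Proposition \ref{propBoxes}(ii) applies to the scales $m>K+j$. Summing over boxes gives
$$\PP\big(\mathbf Y(t+h)\in\cA,\ \mathbf Y(t+h')\in\cA\big)\le(1+O(1/K))\,g\,\gamma(\cB_j).$$
For $j=N$ this holds with no condition on $h-h'$. We integrate over $h$ and $h'$, each time using the least available $j$. By Lemma \ref{lemBallot},
\begin{align}
\E\cN^2&\le(1+O(1/K))g^2+O\Big(g\,\mu(0,\beta)\sum_{j=1}^N\epsilon_{j-1}e^{j-c_1\langle j\rangle^{1/10}}\Big)\nonumber\\
&\le(1+O(1/K))g^2+O\big(K^{30}e^{-K}g\,\mu(0,\beta)\big).\label{secondmoment}
\end{align}

If $\alpha=0$, then $\mu(0,\beta)\ll g$, so $\cN$ has variance $O(g^2/K)$. Part (i) follows from \eqref{firstmoment} and the inequalities of Chebyshev and Markov. If $\beta=0$, then \eqref{firstmoment}, \eqref{secondmoment} and Cauchy--Schwarz give
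$$\PP(\cN^*>0)\ge\frac{(\E\cN^*)^2}{\E\cN^2}\gg\frac{g}{g+\mu(0,0)}.$$
Here $g\gg\mu(\alpha,0)$, and $\mu(\alpha,0)/\mu(0,0)=(1+\alpha)e^{-\lambda\alpha-\alpha^2/(2N)}\le1$. Since $\lambda\le\sqrt2$, part (ii) follows.
\end{proof}

\section{Deducing Theorems \ref{thmMoments} and \ref{thmMax} and Corollary \ref{corDedekind}}\label{secDeduce}

Take $H=H_0+1$, which does not depend on $K$. Choose $A=A(K)$ as in Proposition \ref{propCount}. Suppose that $h$ is counted by $\cN^*(t)$. Then $R(t+h)\le A$, and by \eqref{inA},
$$\Re P(\tfrac12+it+ih)=\frac{\kappa V}{\sqrt2}+O_K(1).$$
So Proposition \ref{propConverse} gives
\begin{equation}\label{key}
\int_{-H_0\ell}^{H_0\ell}F(t+h+y/\ell)^2\frac{\dd y}{1+y^2}\gg_Ke^{\sqrt2\kappa V}.
\end{equation}
Recall that $N=\log\log T+O_K(1)$.

\begin{proof}[Proof of Theorem \ref{thmMoments}]
Take $\alpha=0$, and let $\beta$ run over the admissible multiples of $5$. We use subscripts to show the dependence on $\beta$. By \eqref{inA}, the sets $\cA_\beta$ are disjoint. Integrating \eqref{key} over $h$ therefore gives
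$$\int_{-H}^HF(t+h)^2\dd h\gg_K\sum_\beta\cN^*_\beta(t)e^{\sqrt2\kappa V_\beta}.$$
Give $\beta$ the weight $\gamma(\cA_\beta)e^{\sqrt2\kappa V_\beta}$. By Proposition \ref{propCount}(i) and Markov's inequality, with probability $1-O(1/K)$ the $\beta$ with $\cN_\beta^*(t)\ge\frac12\gamma(\cA_\beta)$ carry at least half of the total weight. Choose $K$ so that the exceptional probability is at most $\varepsilon$. For all remaining $t$, Lemma \ref{lemBallot} gives
$$\int_{-H}^HF(t+h)^2\dd h\gg_K\sum_\beta\mu(0,\beta)e^{\sqrt2\kappa V_\beta}=e^{\kappa^2N}\sum_\beta\frac{1+\beta}{N^{3/2}}\exp\Big(-\frac{(V_\beta-\sqrt2\kappa N)^2}{2N}\Big).$$

If $\kappa<1$, keep the terms with $|V_\beta-\sqrt2\kappa N|\le\sqrt N$. There are $\asymp\sqrt N$ of them, each with $\beta\asymp N$, and they contribute $\gg e^{\kappa^2N}$. If $\kappa=1$, the terms with $\sqrt N\le\beta\le2\sqrt N$ contribute $\gg e^NN^{-1/2}$. If $\kappa>1$, the term $\beta=0$ contributes
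$$\mu(0,0)e^{\sqrt2\kappa\lambda N}\asymp e^{(2\kappa-1)N}N^{-3\kappa/2}.$$
In each case the result is $\gg_K\mathcal Z_\kappa(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMax}]
Take $\beta=0$. If $\cN^*(t)>0$, then \eqref{key} gives
$$\max_{|h|\le H}F(t+h)\gg_Ke^{\kappa V/\sqrt2}\asymp_K\left(\frac{e^{\alpha/\sqrt2}\log T}{(\log\log T)^{3/4}}\right)^\kappa.$$
For (i), take $\alpha=0$ and apply Proposition \ref{propCount}(i) with $K$ large in terms of $\varepsilon$.

For (ii), fix one large value of $K$. Take $\alpha=\sqrt2y+C$, where the constant $C$ is large enough to absorb the implied constants above. This pair is admissible for $0\le y\le\log\log T$, and
$$\sqrt2\alpha+\frac{\alpha^2}{2N}=2y+\frac{y^2}{\log\log T}+O(1).$$
The claim follows from Proposition \ref{propCount}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corDedekind}]
For $L_1=\zeta_{\mathbb K}$ we have $|b_1(p^\nu)|\le[\mathbb K:\mathbb Q]$, which gives (L1). Property (L2) follows from the functional equation, as in Lemma \ref{lemAutomorphic}. For unramified $p$, the coefficient $b_1(p)$ is the number of fixed points of Frobenius on $G/G'$. By Burnside's lemma, the mean square of the number of fixed points over $G$ is $\varrho$. So the Chebotarev density theorem, with its classical error term, gives (L3) with $c_{11}=\varrho$.
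\end{proof}

\end{document}
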